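\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.6em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\id}{\operatorname{id}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\Minv}{\mathcal M}
\newcommand{\He}{\mathscr H_{\mathrm e}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathbf g}

\title[Entropy functions of minimal diffeomorphisms]
{Realizing Prescribed Entropy Functions\\ by Minimal Diffeomorphisms\\ of Closed Three-Manifolds}
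\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be any closed connected three-manifold. For a compact metrizable Choquet simplex $\mathscr S$ and a nonnegative affine upper semicontinuous function $\mathfrak e$ on $\mathscr S$, we construct a \emph{minimal} $C^\infty$ diffeomorphism $h$ of $M$, isotopic to $\id_M$, whose invariant measures contain $(\mathscr S,\mathfrak e)$ as a closed face. Only finitely many ergodic measures lie outside this face, and they have zero entropy. Hence
\[
 \He(h)=\{0\}\cup\mathfrak e(\operatorname{ex}\mathscr S),
 \qquad \htop(h)=\max\mathfrak e .
\]
In particular, on every such $M$, Katok's intermediate-entropy conjecture fails for a minimal diffeomorphism with finitely many ergodic measures. Its ergodic measure of positive entropy can be isomorphic to any ergodic system of finite positive entropy. Minimal counterexamples also accumulate at $\id_M$. The construction uses an open book decomposition and needs no circle action on $M$.
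\end{abstract}

\maketitle

\section{Introduction}

A smooth surface diffeomorphism of positive entropy contains horseshoes \cite{Katok}. It therefore has many compact invariant sets, and ergodic measures of every smaller entropy. Herman showed that the first conclusion fails in dimension four, by constructing a minimal diffeomorphism of positive entropy \cite{Herman}. For homeomorphisms such examples exist already on the two-torus \cite{Rees,BCL}. The second conclusion was expected to hold in all dimensions. Write $\Minv(f)$ for the invariant probability measures of $f$, and $\He(f)$ for the set of entropies of its ergodic measures.

\begin{conjecture}[Katok]
If $f$ is a $C^2$ diffeomorphism of a closed manifold, then
\[
 [0,\htop(f))\subseteq\He(f).\tag{IE}\label{IE}
\]
\end{conjecture}

Lin and Tian \cite{LT} disproved this in every dimension $d\geq3$. Downarowicz and Serafin \cite{DS} had realized every nonnegative affine upper semicontinuous function on a metrizable Choquet simplex as the entropy function of a minimal subshift. Lin and Tian make this subshift an isolated invariant set of a smooth diffeomorphism, by adding a drift that vanishes exactly on it. Their examples are highly reducible: they are the identity on an open set, and all their entropy lies on an isolated Cantor set.

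This leaves the question whether \eqref{IE} holds when the manifold is a single indecomposable piece of dynamics. The usual source of minimal systems with entropy does not settle it, since skew products with hyperbolic fibers over a rotation do have intermediate entropies \cite{Sun}. We show that the answer is negative under the strongest topological form of indecomposability, in the lowest possible dimension, and on every manifold of that dimension.

Such a statement has to overcome a second difficulty. The general existence theorem for minimal diffeomorphisms, due to Fathi and Herman \cite{FH} and based on the method of Anosov and Katok \cite{AK}, requires a locally free circle action. Most three-manifolds have none. For example, the recent preprint \cite{Flat} asks whether the flat Hantzsche--Wendt manifold admits even a minimal homeomorphism. Our construction therefore cannot start from a circle action.

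A homeomorphism is \emph{minimal} if all its orbits are dense. We write $\Diff^\infty_0(M)$ for the group of $C^\infty$ diffeomorphisms isotopic to the identity. Subshifts are two-sided and have finite alphabet, and $\sigma$ denotes the shift. Manifolds need not be orientable.

\subsection{Main results}

\begin{theorem}\label{thm:main}
For every closed connected smooth three-manifold $M$ there is an integer $m$ with the following property. Let $\mathscr S$ be a nonempty compact metrizable Choquet simplex, and let $\mathfrak e:\mathscr S\to[0,\infty)$ be affine and upper semicontinuous. Then there is a minimal $h\in\Diff_0^\infty(M)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item there is an affine homeomorphism $\Phi$ from $\mathscr S$ onto a closed face of $\Minv(h)$ with $h_{\Phi(p)}(h)=\mathfrak e(p)$ for all $p\in\mathscr S$;
\item $\Minv(h)$ is the convex hull of $\Phi(\mathscr S)$ and of measures $\nu_0,\dots,\nu_m$ of zero entropy, so at most $m+1$ ergodic measures lie outside $\Phi(\operatorname{ex}\mathscr S)$;
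\item $\He(h)=\{0\}\cup\mathfrak e(\operatorname{ex}\mathscr S)$ and $\htop(h)=\max\mathfrak e$.
\end{enumerate}
\end{theorem}

The construction preserves the measurable dynamics as well as the entropy.

\begin{theorem}\label{thm:subshift}
Let $M$ and $m$ be as above, and let $Y$ be an infinite minimal subshift. There are a minimal $h\in\Diff_0^\infty(M)$, an invariant Borel set $Y_0\subset Y$ of full measure for every $\mu\in\Minv(\sigma|_Y)$, and an injective Borel map $\chi:Y_0\to M$ with $\chi\circ\sigma=h\circ\chi$, such that $\chi_*$ is an affine homeomorphism from $\Minv(\sigma|_Y)$ onto a closed face of $\Minv(h)$. Moreover, $\Minv(h)$ is the convex hull of this face and of measures $\nu_0,\dots,\nu_m$ of zero entropy.
\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be a closed connected smooth three-manifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every compact set $A\subset[0,\infty)$ containing $0$ equals $\He(h)$ for some minimal $h\in\Diff_0^\infty(M)$.
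\item For every ergodic automorphism of a Lebesgue space with finite positive entropy, there is a minimal $h\in\Diff_0^\infty(M)$ with finitely many ergodic measures, one of which is isomorphic to the given system while all the others have zero entropy.
\end{enumerate}
\end{corollary}

By Katok's theorem, dimension three is the smallest in which a minimal smooth diffeomorphism can have positive entropy. As in \cite{LT}, counterexamples also occur near the identity.

\begin{theorem}\label{thm:near}
On every closed connected smooth three-manifold $M$ there are minimal diffeomorphisms $h_j\to\id_M$ in the $C^\infty$ topology, each with finitely many ergodic measures, such that $\He(h_j)=\{0,c_j\}$ with $c_j>0$ and $c_j\to0$.
\end{theorem}

\begin{remark}
We do not remove the measures $\nu_i$. Thus the theorems do not answer Herman's question on strictly ergodic diffeomorphisms of positive entropy \cite[p.~141]{Katok}. We also do not claim that $h$ preserves a volume.
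\end{remark}

\medskip
\noindent\textbf{Proof strategy and organization.}
We obtain $h$ as a limit of maps for which every orbit converges either to a copy $K$ of $Y$ or to one of $m+1$ rigidly rotating solid tori, the \emph{cores}. Given an open set $U$, we perturb such a map, within this class, so that $K$ and all the cores meet $U$.

The main core surrounds the binding of an open book and extends along several pages, where it intercepts all orbits. The other cores cancel the twisting that it creates, as in Wilson's plug \cite{Wilson}. A core can be shrunk by an arbitrarily small perturbation. In the slow layer that this frees, the plugins of Berger, Gourmelon, and Helfter \cite{BGH} realize large changes of coordinates at small cost. We use them to carry $U$ along a page to the binding, and then into the cores. The set $K$ is isolated by a drift, following Lin and Tian. To move it, we switch off the drift near $K$, create a homoclinic orbit through $U$ that respects the Lyapunov function, reroute a small part of $K$ along it, and switch the drift on again.

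Section~\ref{sec:pre} collects the inputs. Section~\ref{sec:model} defines the class of maps and its basic perturbations. Section~\ref{sec:reach} moves the cores and $K$ into $U$. Section~\ref{sec:limit} proves Theorems~\ref{thm:main} and~\ref{thm:subshift} and Corollary~\ref{cor}, and Section~\ref{sec:near} proves Theorem~\ref{thm:near}.

\section{Preliminaries}\label{sec:pre}

Put $\T=\R/\Z$. Convergence and smallness of smooth objects always refer to the $C^\infty$ topology.

\subsection{Subshifts and horseshoes}

\begin{lemma}\label{lem:inputs}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item \cite[Theorem~1]{DS} For $(\mathscr S,\mathfrak e)$ as in Theorem~\ref{thm:main}, there are an infinite minimal subshift $Y$ and an affine homeomorphism $\mathscr S\to\Minv(\sigma|_Y)$ carrying $\mathfrak e$ to the entropy function.
\item \cite[Lemma~2.2]{LT} Every subshift is conjugate to a hyperbolic set of saddle type of a compactly supported diffeomorphism $G$ of the open disk.
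\end{enumerate}
\end{lemma}

By Smale's theorem \cite{Smale}, $G$ is joined to the identity by a compactly supported isotopy.

\subsection{Flat functions and Lyapunov functions}

A function is \emph{flat} on a set if it vanishes there with all its derivatives. Every closed set is the zero set of a smooth function $\rho\geq0$, and replacing $\rho$ by $e^{-1/\rho}$ makes it flat there. If $v$ is flat on a compact set $A$, then
\begin{equation}\label{eq:flat}
 \kappa_nv\longrightarrow0
\end{equation}
for suitable cutoffs $\kappa_n$ equal to $1$ near $A$. Indeed, take $\kappa_n$ supported within distance $1/n$ of $A$, with $j$th derivatives $O(n^j)$.

The next lemma is a form of \cite[Lemma~3.2]{LT}.

\begin{lemma}\label{lem:lyap}
Let $g$ be a homeomorphism of a compact metric space $\Lambda$, and let $L$ be continuous with $L\circ g\geq L$. If $L$ vanishes on the set $\{L\circ g=L\}$, then this set is all of $\Lambda$.
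\end{lemma}

\begin{proof}
The sequence $L(g^nx)$ is monotone and bounded, so both limit sets of $x$ lie in $\{L\circ g=L\}$. Hence the sequence tends to $0$ at both ends, and it is constant.
\end{proof}

\subsection{Plugins}\label{ss:plug}

Let $\alpha=p/q$ in lowest terms, let $\mathcal A=[r_1,r_2]\times\T$, and put
\[
 T(r,\theta,\tau)=(r,\theta+\alpha,\tau+1).
\]
Let $\mathcal D$ be the group of time-one maps of time-dependent $T$-invariant vector fields on $\mathcal A\times\R$ that vanish for $r$ near $r_1$ and $r_2$. Let $u:\R\to(0,\infty)$ be smooth and equal to a constant $c$ outside $(0,1)$. The substitution $\tau=\int_0^z\dd z/u$ turns $T$ into the time-one map $f_u$ of $u\,\partial_z+\alpha\,\partial_\theta$. It turns a map $S$ commuting with $T$ into a map $S_u$ commuting with $f_u$.

Call $S$ \emph{pluggable} if the following holds for every $k$ and $\varepsilon$ and all sufficiently small $c$. There are such a function $u$ and a diffeomorphism $H$ of $\R\times\T\times\R$, supported in $\mathcal A\times\R$, with
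\[
 H=\id\ \text{ for }z\leq0,\qquad H=S_u\ \text{ for }z\geq1,
\]
such that $\|u\|_{C^k}<\varepsilon$ and $Hf_uH^{-1}$ is $\varepsilon$-close in $C^k$ to the rotation by $\alpha$. Thus a small perturbation of $f_u$ applies $S$ to the orbits that cross the layer $0\leq z\leq1$.

We single out one type of map. Let $B=I_1\times I_2$ be a rectangle with coordinates $(y_1,y_2)$, embedded in $\intr\mathcal A$ and disjoint from its other rotates by multiples of $1/q$. Objects over $B$ that are $q$-periodic in $\tau$ are extended by $T$-invariance. Let $\upsilon:\intr I_1\to\R$ be an increasing diffeomorphism that equals $\pm\exp\exp(1/d)$ near the endpoints, where $d$ is the distance to them. The fields $D=\partial_\upsilon$ and $N=-\upsilon\,\partial_\upsilon$ are flat at the endpoints, and $\exp(sN)_*D=e^{-s}D$. A \emph{shear} is the time-one map of $\gamma(y_2,\tau)D$, where $\gamma$ is $q$-periodic in $\tau$ and vanishes near $\partial I_2$.

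The following result and its proof are due to Berger, Gourmelon, and Helfter \cite{BGH}. We give the argument because we need the rotation $\alpha$ and control of the support.

\begin{lemma}\label{lem:plug}
Every $S\in\mathcal D$ is pluggable. For a shear one may take $u\equiv c$.
\end{lemma}

\begin{proof}
Rescaling $z$ allows any fixed interval in place of $[0,1]$. Products of pluggable maps are pluggable: place the two layers one after the other, start the second at a level where $\tau\in q\Z$, and compose the two maps $H$.

Limits of pluggable maps are pluggable. Indeed, given $k$ and $\varepsilon$, choose $u$ small and equal to a constant $c_0$, independent of $c$, on $[1/3,2/3]$. If $G$ commutes with $T$ and is close enough to the identity, in terms of $c_0$, we may interpolate linearly between $\id$ and $G_u$ on this interval. This realizes $G$ within the given tolerance for all small $c$. Now write a limit as $G\circ S$ with $S$ pluggable, and use the product construction.

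By the Trotter and commutator formulas, the $T$-invariant fields whose flows are pluggable form a closed Lie algebra $\mathfrak p$. It contains three kinds of fields, for each of which $u\equiv c$ suffices. Let $\lambda(z)$ increase from $0$ to $1$ inside $(0,1)$.

For a field $X=X_1(y)\partial_1+X_2(y)\partial_2$, take $H=\exp(\lambda(z)X)$. For a field $\nu(y)\partial_\tau$, take $H(y,z)=(y,z+c\lambda(z)\nu(y))$. For a shear, put $s=c^{-1/2}$ and
\[
 H=\exp\bigl(s\,\lambda_1(z)\kappa(y_2)N\bigr)\circ
   \exp\bigl(\lambda(z)\gamma(y_2,z/c)D\bigr).
\]
Here $\kappa$ is a cutoff equal to $1$ on the support of $\gamma$, and $\lambda_1$ is supported in $(0,1)$ and equals $1$ near the support of $\lambda'$. Where $\lambda$ is constant, the second factor commutes with $f_u$, and the error is $O(sc)$. Where $\lambda_1=1$, the $C^k$ error is $O(e^{-s}c^{-k})$. Both tend to zero.

Now let $B=[-2,2]^2$, and let $X$ be supported in $(-1,1)^2$. On $[-1,1]^2$ a shear field can be taken equal to $\gamma(\tau)\partial_1$ or to $\gamma(\tau)(y_1+3)\partial_1$, and
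\[
 [\gamma\partial_1,(y_1+3)X]-[\gamma\,(y_1+3)\partial_1,X]
 =\gamma\,(X+X_1\partial_1).
\]
So $\mathfrak p$ contains every field $\gamma(\tau)X$. By density it contains every invariant field supported over $(-1,1)^2$ that has no $\partial_\tau$ component. If $\nu=y_1$ on $[-1,1]^2$, then
\[
 [v\partial_1,\nu\partial_\tau]=v\,\partial_\tau-\nu(\partial_\tau v)\partial_1,
\]
which supplies the last component. A partition of unity now gives all invariant fields. Time-dependent flows are limits of products of autonomous ones.
\end{proof}

\subsection{Open books and flanges}

Every closed connected three-manifold $M$ has an open book decomposition, by \cite{Alexander} in the orientable case and \cite{BE} otherwise. After plumbing Hopf bands, we may assume that the binding is connected and that the page has negative Euler characteristic. The complement of the binding is then the mapping torus of a compactly supported diffeomorphism $\phi$ of a once-punctured surface $F$. Let $(r,\theta)$ be polar coordinates at the puncture.

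Let $\pi:\widetilde F\to F$ be the covering associated with the loop around the puncture. It is an open annulus, one end of which projects diffeomorphically onto the end of $F$. Compactly supported diffeomorphisms of $F$ lift canonically to it. A \emph{flange} is a closed neighborhood $A\subset\widetilde F$ of that end, bounded by a smooth simple closed curve, with $\pi(\intr A)=F$.

A vector field $\xi$ on $F$ is \emph{escaping} if it equals $-r\partial_r$ near the puncture and the forward orbits of a dense set of points tend to the puncture. It is \emph{compatible} with $A$ if its lift points strictly out of $A$ along $\partial A$.

\begin{lemma}\label{lem:flange}
There are flanges $A_1,\dots,A_m,A_{m+1}=\phi(A_1)$ and escaping fields $\xi_1,\dots,\xi_m$ such that $\xi_j$ is compatible with both $A_j$ and $A_{j+1}$.
\end{lemma}

\begin{proof}
Consider the equivalence relation on flanges generated by having a common compatible escaping field. Compatibility is an open condition. So a flange that has such a field is equivalent to its images under compactly supported isotopies of $F$.

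Let $\Gamma\subset F$ be a trivalent spine, thickened by disks at the vertices and bands along the edges. Choose $\xi$ with one source in each disk and one saddle in each band, pointing outward along the boundaries of the disks and the free sides of the bands. We may arrange that every orbit off $\Gamma$ tends to the puncture.

Lift the complement of the thickening to the distinguished end of $\widetilde F$. Add all lifted disks and bands adjacent to it, and round the corners. This gives a flange $A_\Gamma$. Its boundary consists of arcs of boundaries of disks and free sides of bands, so $\xi$ is compatible with it. By uniqueness of thickenings, the class of $A_\Gamma$ depends only on the isotopy class of $\Gamma$.

Collapse an edge of $\Gamma$ that is not a loop. Its band and its two disks together form a disk along whose boundary $\xi$ points outward. So the same $\xi$ is compatible with the flange of the collapsed spine. Hence spines that differ by a Whitehead move have equivalent flanges. Any two trivalent spines are related by isotopies and Whitehead moves, since the dual ideal triangulations are related by flips \cite{Hatcher}. Apply this to $\Gamma$ and $\phi(\Gamma)$.
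\end{proof}

After rescaling $r$, we can parametrize a neighborhood of each $A_j$ by $(r,\theta)\in(0,11]\times\T$ so that $\partial A_j=\{r=10\}$. We require that $\pi$ be the identity on $\{r\leq9\}$, that no other point project into $\{r\leq9\}$, and that $\phi=\id$ and $\xi_j=-r\partial_r$ there. Fix $s_0\in(0,1/10)$ so that Lemma~\ref{lem:flange} remains true for the flanges $\{r\leq10-s\}$ with $0\leq s\leq s_0$.

\begin{lemma}\label{lem:height}
There are smooth functions $\eta_j$ on $(0,11]\times\T$, vanishing for $r\leq9$, whose values at distinct points with the same projection differ by at least $20$.
\end{lemma}

\begin{proof}
The loop around the puncture generates a maximal cyclic subgroup of the free group $\pi_1(F)$. The cosets of such a subgroup admit an invariant total order \cite{ADS}. So the fibers of $\pi$ have locally constant orders. Over each small open subset of $F$, give the finitely many relevant sheets constant heights that increase by at least $20$ in this order. Average these heights with a partition of unity on $F$.
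\end{proof}

\section{The open-book construction}\label{sec:model}

\subsection{Models}

Write the mapping torus as $F\times\R/(y,t)\sim(\phi(y),t+m\ell)$ with $\ell$ large. Near the binding, $(r,2\pi t/m\ell)$ are polar coordinates on a meridian disk. The $j$th \emph{arm} is the image of
\[
 (r,z,\theta)\longmapsto\bigl(\pi(r,\theta),\ j\ell+\eta_j(r,\theta)+z\bigr),
 \qquad r\leq11,\quad|z|\leq9 .
\]
By Lemma~\ref{lem:height}, the arms are embedded, and they are disjoint for large $\ell$. Their union with the tube $\{r\leq9\}$ is a solid torus $P\times\T\subset M$, where $P$ is a disk with $m$ protruding sectors. In an arm, $\partial_t=\partial_z$. We draw $r$ horizontally and $t$ vertically.

Using the coordinates $(r,z)$ of the arms, define disjoint closed disks $Q^0,\dots,Q^m\subset P$. The disk $Q^0$ consists of $\{r\leq2\}$ and, in every arm, a long and a short \emph{tooth}
\[
 [2,10]\times[-7,-1],\qquad [2,5]\times[3,5].
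\]
The disk $Q^j$ is the subset
\[
 \bigl([4,10]\times[1,7]\bigr)\setminus\bigl([4,7)\times(2,6)\bigr)
\]
of the $j$th arm. Thus the short tooth reaches into the mouth of $Q^j$, and for $r\geq8$ the set $Q^j$ is the mirror image of the long tooth. For $0\leq s<s_0$, let $Q^i_s$ be obtained by moving all sides of $Q^i$ inward by $s$. Put
\[
 Q_s=\bigcup_iQ^i_s,\qquad V^i_s=Q^i_s\times\T,\qquad V_s=Q_s\times\T .
\]
The solid tori $V^i_s$ are the \emph{cores}.

Fix a smooth function $\omega$ on $P$, supported in the union of $\{r<4\}$ and the interiors of the arms. We require that $\omega=1$ near $Q^0\cup\{r\leq3\}$, that $\omega=-1$ near each $Q^j\cup([6,7]\times[1,7])$, and that $\omega$ be odd in $z$ for $r\geq8$.

A \emph{model} with parameter $s$ is the time-one map $f$ of a vector field
\[
 Z=a\,\partial_t+\alpha\,\omega\,\partial_\theta .
\]
Here $\alpha\in\R$, and $a\geq0$ is a smooth function on $P$ with zero set $Q_s$. It is even in $z$ on the parts $r\geq8$ of the arms. It is constant near $\partial P$, and is extended to $M$ by that constant. On the cores, $f$ is the rotation by $\pm\alpha$.

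In $P\times\T$ the flow of $Z$ preserves $r$. An orbit entering an arm with $r\leq10-s$ is stopped by the long tooth. An orbit entering with $r>10-s$ leaves with the same $(r,\theta)$, because $\int\omega/a\dd z=0$. Since every flange covers $F$, it follows that \emph{every orbit converges to $V_s$ in both time directions}.

The \emph{chamber} is the rectangle
\[
 E_s=(2-s,3)\times(-1-s,3+s)
\]
between the two teeth of the first arm. A \emph{loaded model} is the time-one map $g$ of $Z+\zeta$, where $\zeta$ is a time-dependent field supported in $\intr C\times\T$ for some closed rectangle $C\subset E_s$. Equivalently, $f^{-1}g$ is isotopic to the identity with compact support in $E_s\times\T$. Put
\[
 \Lambda(g)=\bigcap_{n\in\Z}g^n(C\times\T).
\]
This set does not change when $C$ is enlarged. Every orbit of $g$ converges, in each time direction, to $V_s$ or to $\Lambda(g)$.

By compactness, for each neighborhood $\Omega$ of $\Lambda(g)$ there is $n_0$ such that
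\begin{equation}\label{eq:iso}
 \bigcap_{|n|\leq n_0}g^n(C\times\T)\subset\Omega .
\end{equation}
In particular, $\Lambda(g')\subset\Omega$ for small perturbations $g'$ supported in a fixed compact subset of $E_s\times\T$.

A point outside $V_s$ is \emph{regular} if, in each time direction, its orbit converges to a circle $\{w\}\times\T$ with $w$ an interior point of a horizontal side of $Q_s$. This condition is open, both in the point and under small changes of $(a,\alpha)$ with $s$ fixed. Regular points are dense in $M\setminus(V_s\cup(E_s\times\T))$.

\subsection{States}

Fix an infinite minimal subshift $Y$. A \emph{standard state} is a triple $\g=(g,\chi,V_s)$, where $g$ is a loaded model with parameter $s$, and $\chi$ conjugates $\sigma|_Y$ to the restriction of $g$ to $K=\Lambda(g)$. We also require a smooth function $L$ near $K$, without critical points, such that:
\begin{enumerate}[label=\textup{(L\arabic*)}]
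\item $L=0$ on $K$, and $L\circ g-L$ is nonnegative and flat on $K$;
\item the action of $Dg$ on the planes $\ker\dd L$ over $K$ is uniformly hyperbolic of saddle type.
\end{enumerate}
A \emph{state} is a triple $H\g=(HgH^{-1},H\chi,H(V_s))$ with $\g$ standard and $H\in\Diff^\infty(M)$.

Fix a complete metric $d_\infty$ on $\Diff^\infty(M)$, and let $d_*$ be the Kantorovich metric on probability measures. For states $\g=(g,\chi,V)$ and $\g'=(g',\chi',V')$, put
\begin{multline*}
 \Delta(\g',\g)=d_\infty(g',g)
 +\sup_{\mu\in\Minv(\sigma|_Y)}\int d(\chi',\chi)\dd\mu\\
 +\sup_{\nu\in\Minv(g'|_{V'})}d_*\bigl(\nu,\Minv(g|_V)\bigr).
\end{multline*}
This quantity is not symmetric, but it satisfies the triangle inequality. Write $\g_n\to\g$ if $\Delta(\g_n,\g)\to0$. This convergence is preserved by a fixed conjugation. If $g_n\to g$, the third term tends to zero whenever the cores of $\g_n$ avoid a fixed neighborhood of $K$, because all $g$-invariant measures are carried by $K\cup V$. This will hold in every perturbation below.

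\begin{lemma}\label{lem:start}
Standard states exist.
\end{lemma}

\begin{proof}
Take a model with $\alpha=0$. Place the map $G$ of Lemma~\ref{lem:inputs}(ii), its hyperbolic set $X\cong Y$, and an isotopy $(G_\lambda)$ from $\id$ to $G$ inside $\intr C$. Let $\kappa$ be a cutoff supported in $\intr C$ and equal to $1$ near the support of the isotopy. Let $\varphi_\lambda$ be the time-one map of $(1-\lambda\kappa)a\,\partial_t$. Choose $\lambda:\T\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1/2$. On $E_s\times\T$, put
\[
 g(w,\theta)=\bigl(\varphi_{\lambda(\theta)}G_{\lambda(\theta)}(w),\ \theta+\varepsilon\rho(w,\theta)\bigr).
\]
Here $\varepsilon$ is small, and $\rho\geq0$ is compactly supported, vanishes for $\theta=1/2$, is flat on $X\times\{0\}$, and has no other zeros in $C\times\T$.

The invariant slice $\theta=1/2$ does not meet $\Lambda(g)$. Lemma~\ref{lem:lyap}, with $L=\theta\in(-1/2,1/2)$, gives $\Lambda(g)=X\times\{0\}$. Conditions (L1) and (L2) are immediate.
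\end{proof}

The next proof uses isolating blocks in the sense of Conley and Easton \cite{CE}.

\begin{lemma}\label{lem:connected}
Let $g$ be a loaded model with $\Lambda(g)$ totally disconnected. Then the regular points of $E_s\times\T$ form a connected open set. For a standard state this set is also dense in $E_s\times\T$.
\end{lemma}

\begin{proof}
Regard $Z+\zeta$ as periodic in time, and suspend it to a flow on $M\times\T$. This flow enters the block $\mathcal B=C\times\T^2$ transversally through its bottom face $\mathcal B^-$, and leaves through its top face $\mathcal B^+$. It is tangent to the lateral faces, and all orbits near them cross $\mathcal B$.

Let $A$ be the compact set of points that stay in $\mathcal B$ for all positive time. Both $\mathcal B$ and $\mathcal B\setminus A$ deformation retract onto $\mathcal B^+$. By Lefschetz duality,
\[
 \check H^k(A,A\cap\mathcal B^-)\cong H_{4-k}(\mathcal B,\mathcal B\setminus A)=0
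 \quad\text{for all }k.
\]
The forward images of $A$ decrease to the suspension of $\Lambda(g)$, and their inclusions in $A$ are homotopy equivalences. This suspension has dimension at most one. By continuity of \v Cech cohomology,
\[
 \check H^2(A\cap\mathcal B^-)\cong\check H^2(A)=0.
\]
Duality in the three-manifold $\mathcal B^-$ shows that $\mathcal B^-\setminus A$ is connected. So the space of regular orbits in $E_s\times\T$ is connected. The regular points form an infinite cyclic cover of it. This cover is connected, because it contains the connected invariant strip to the left of $C$.

For a standard state, (L1) and (L2) give an expanding invariant cone field near $K$. Small neighborhoods of $K$ have small components, so no curve tangent to the cones stays in such a neighborhood for all positive time. Hence the points that converge to $K$ form a meager set. The same holds in negative time.
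\end{proof}

\subsection{Elementary perturbations}

Let $Z'$ be a model field close to $Z$, with parameter $s'\geq s$. Replace $Z+\zeta$ by $Z'+\zeta+\kappa\,(Z-Z')$, where $\kappa$ equals $1$ on $C$ and is supported in a slightly larger rectangle. The dynamics in $C\times\T$ does not change, so a standard state becomes a nearby standard state. We use this for the first three operations below.

\emph{Changing the rotation.} We may make $\alpha$ rational or irrational.

\emph{Erosion.} For any $s'\in(s,s_0)$, replace $a$ by $a+cb$ with $c\to0$. Here $b\geq0$ is supported near $Q_s$, vanishes on $Q_{s'}$, is positive on $Q_s\setminus Q_{s'}$, and has the mirror symmetry required of $a$.

\emph{Normalization.} Let $\delta>0$ be small. Let $e(d)$ be smooth, zero for $d\leq0$, positive for $d>0$, equal to $e^{-1/d}$ for small $d>0$, and equal to $1$ for $d\geq\delta$. Define a function $a_0$ near $Q_s$ by $a_0=e(d)$ along each side, where $d$ is the signed distance from that side. Use the sum of the two such functions at a convex corner of $Q_s$, and their product at a concave corner. A model is \emph{normal} if $\alpha$ is rational and $a$ is a constant multiple of $a_0$ near $Q_s$. Since $a$ is flat on $Q_s$, \eqref{eq:flat} shows that $(1-\kappa_n)a+c_n\kappa_na_0\to a$ for small $c_n>0$. So normal models are dense, for each $\delta$.

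\emph{Symmetries.} If $\psi$ is compactly supported in $\intr Q_s$, then $\psi\times\id_\T$ fixes the state $\g$.

Consider a normal model and a segment $[r_1,r_2]$ of a horizontal side of $Q_s$, at distance at least $\delta$ from its endpoints. Just outside this segment, $a$ depends only on $t$. With $\tau=\int\dd t/a$, the model becomes the map $T$ of Section~\ref{ss:plug}, with rotation $\pm\alpha$. We call such a region an \emph{end}.

\begin{lemma}\label{lem:smooth}
Let $g$ be a loaded normal model with parameter $s$. Let $W$ be a diffeomorphism of $M\setminus V_s$ that is the identity near $V_s$, except in finitely many disjoint ends, where it agrees with elements of $\mathcal D$. Let $s'\in(s,s_0)$. Then there are maps $g_n$, obtained from $W^{-1}gW$ by changing the model near $V_s$ to one with parameter $s'$, and diffeomorphisms $H_n$ of $M$, such that
\[
 H_ng_nH_n^{-1}\longrightarrow g.
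\]
The maps $H_n$ equal $W$ outside a given neighborhood of $V_s$. They are the identity on $V_{s'}$ and on a given compact subset of $\intr V_s$.
\end{lemma}

\begin{proof}
Note that $W^{-1}gW=g$ near $V_s$. Erode with a function $b$ that is supported very close to $Q_s$, equals $1$ on a thin layer inside $\partial Q_s$, and depends only on $t$ in the ends. The speed in this layer is $c$.

Assign disjoint intervals of depth in the layer to the different ends. On each interval, replace $c$ by the function $u$ that Lemma~\ref{lem:plug} gives for the corresponding $S\in\mathcal D$. Shift the intervals by $O(c)$ so that they begin at levels where $\tau\in q\Z$. Use the resulting function of depth along all horizontal sides, returning to $c$ near the corners. This preserves the mirror symmetry, so we obtain models that converge to the original one.

In each end, the new time coordinate $\tau$ extends into the layer. Extend $W$ as $S$ in this coordinate, so that it commutes with the new model. If orbits leave $V_s$ through the end, the map $H$ of Lemma~\ref{lem:plug} joins $S$ to the identity at greater depth. If orbits arrive through the end, use the pair $(u,H)$ for $S^{-1}$, and take $H\circ S_u$. This defines $H_n$. The conjugated map equals $g$ or the new model outside the plugin layers, and it tends to the rotation inside them.
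\end{proof}

\begin{lemma}\label{lem:slide}
Let $\g$ be a standard state with parameter $s$. Let $x$ and $x'$ be joined by a path of regular points, and let $s'\in(s,s_0)$. There are standard states $\g_n$ with parameter $s'$ and diffeomorphisms $H_n$ such that $H_n\g_n\to\g$ and $H_n(x')=x$. The maps $H_n$ fix a given compact subset of $\intr V_s$ pointwise, and the rectangle $C$ is enlarged arbitrarily little.
\end{lemma}

\begin{proof}
We may assume that the model is normal, with $\delta$ so small that all orbits through the path come from one end and go to another. A small ball around a point of the path has pairwise disjoint iterates, which accumulate only on $V_s$. So a vector field supported in the ball extends to a $g$-invariant field on $M\setminus V_s$. A finite product of flows of such fields gives a map $W$ that commutes with $g$, is the identity near $K$, and sends $x'$ to $x$. Apply Lemma~\ref{lem:smooth}.
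\end{proof}

A \emph{notch of $V^0_s$} is a rectangle $(2-s,r')\times(z_1,z_2)$, with $r'\leq3$, that spans the space between two consecutive teeth and whose closure misses $C$. The \emph{notch of $V^j_s$} is the rectangle $(6,7+s)\times(2-s,6+s)$ in the $j$th arm. Three sides of a notch lie in one disk $Q^i_s$, and $\omega$ is constant near its closure. The next lemma lets a core extend into its notch.

\begin{lemma}\label{lem:notch}
Let $\g$ be a standard state, and let $x$ lie over a notch of $V^i_s$. Then $\g$ is a limit of states whose $i$th core contains $x$ in its interior. A given compact subset of $\intr V_s$ can be kept in the interiors of the same cores.
\end{lemma}

\begin{proof}
Assume that the model is normal. After reflecting $r$ and $\theta$ if necessary, the notch is $(r_0,r')\times(z_1,z_2)$, its left side lies in $Q_s$, and $\omega=1$. We may write $x=(w_*,0)$, where $w_*$ has radius $r_*$. Fix $r_1\in(r_*,r')$ and a small $d>0$, and put
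\[
 s'=s+2d,\qquad R=[r_0-4d,r_1]\times[z_1-d,z_2+d],\qquad \eta=\frac1{10q}.
\]
Then $R\cap Q_{s'}=R\cap\{r\leq r_0-2d\}$. Choose a vertical coordinate $v=v(z)$ such that $R$ has $|v|\leq1$ and the notch has $|v|<\eta$. Write $a\,\partial_t=\tilde a\,\partial_v$.

Choose an erosion function $b$ with $b\,\partial_t=b_0(r)\partial_v$ on $R$, where $0\leq b_0\leq1$ and $b_0=1$ for $r\geq r_0-d$. Let $\g_\beta$ be the standard state with data $(a+\beta b,\alpha+\beta)$, so that $\g_\beta\to\g$ as $\beta\downarrow0$. Over $R$, the map $g_\beta$ is the rotation by $\alpha$ composed with the time-one map of
\[
 X_\beta=(\tilde a+\beta b_0)\,\partial_v+\beta\,\partial_\theta .
\]
Let $\Psi^u$ be the flow of $(b_0+\tilde a/\beta)\partial_v$. For every $\beta$, the point $\Psi^{-3\eta}(w_*)$ lies in the segment $I=\{r_*\}\times[-4\eta,-2\eta]$.

Fix an isotopy $(\psi_\lambda)_{0\leq\lambda\leq1}$ starting at the identity and supported in
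\[
 R_0=(r_0-4d,r_1)\times(-5\eta,-\eta),
\]
such that $\psi_1^{-1}(I)\subset\intr Q_{s'}$. Let $\lambda(\theta)$ be supported in $(-4\eta,5\eta)$ and equal to $1$ on $[-3\eta,4\eta]$. For $-4\eta\leq\theta\leq6\eta$, put
\[
 H_\beta(w,\theta)=\bigl(\Psi^{\theta+3\eta}\circ\psi_{\lambda(\theta)}\circ\Psi^{-\theta-3\eta}(w),\ \theta\bigr),
\]
and extend $1/q$-periodically in $\theta$. This map is supported over $\intr R$ and commutes with the rotation by $\alpha$. Since $\Psi^u$ fixes $Q_{s'}$, we have $H_\beta^{-1}(x)\in\intr V^i_{s'}$.

It remains to prove that $(H_\beta)_*X_\beta-X_\beta\to0$. If $\dot\psi_\lambda$ denotes the field generating the isotopy, then
\[
 (H_\beta)_*X_\beta-X_\beta=\beta\,\lambda'(\theta)\,(\Psi^u)_*\dot\psi_{\lambda(\theta)},
 \qquad u=\theta+3\eta .
\]
Only $u\in[-\eta,0]\cup[7\eta,8\eta]$ matters. In the first range, $\Psi^u(r,v)=(r,v+ub_0(r))$ on $R_0$. In the second, every point of $R_0$ below the notch has crossed it, so
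\[
 \Psi^u(r,v)=\bigl(r,\ v+ub_0(r)+l_\beta(r)\bigr),
 \qquad
 l_\beta(r)=\int_{-\eta}^{\eta}\frac{\tilde a}{\tilde a+\beta}\dd v .
\]
By normality, each derivative of $\log\tilde a$ is bounded by a constant times a power of $1+|\log\tilde a|$. The integrand equals $1/(1+e^{-y})$ at $y=\log(\tilde a/\beta)$, and all derivatives of this function of $y$ are $O(e^{-|y|})$. Hence $\|l_\beta\|_{C^k}=O(|\log\beta|^{N_k})$ for some $N_k$. The factor $\beta$ now gives $H_\beta\g_\beta\to\g$.
\end{proof}

\section{Reaching a given open set}\label{sec:reach}

\subsection{Moving the cores}

\begin{proposition}\label{prop:cores}
Let $U\subset M$ be open and nonempty. Every state is a limit of states for which $U$ meets the interior of every core.
\end{proposition}

\begin{proof}
Call a pair $(\g,x)$ \emph{good} if the conclusion holds for $\g$ and every neighborhood $U$ of $x$. Goodness is preserved by conjugation and by limits of pairs. Call $x$ \emph{$s$-good} if $(\g,x)$ is good for every standard state $\g$ with parameter $s$. The $s$-good points form a closed set, and we must show that this set is dense.

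By erosion, an $s'$-good point is $s$-good when $s'>s$. Lemma~\ref{lem:slide} gives the following rule.
\begin{enumerate}
\item[$(*)$] Suppose that $\g$ has parameter $s$, and that a path of regular points joins $x$ to a point that is $s'$-good for some $s'>s$. Then $(\g,x)$ is good.
\end{enumerate}
Each step below is proved for all $s$ at once.

\smallskip
\emph{Step 1: the interior of $V^0_s$.}
Suppose that $U$ meets the interiors of $V^0_s,\dots,V^{j-1}_s$. After a symmetry, $U$ contains a point deep inside $V^0_s$ and a point just inside the tip of the short tooth of the $j$th arm. After a slight erosion, the second point lies over the mouth
\begin{equation}\label{eq:mouth}
 (5-s,7+s)\times(2-s,6+s),
\end{equation}
where $s$ is now the new parameter. All points over this rectangle are regular, and it contains the notch of $V^j_s$. By Lemmas~\ref{lem:slide} and~\ref{lem:notch}, an arbitrarily small change of the state makes $U$ meet the interior of the $j$th core as well. The earlier intersections persist. Conjugate back to a standard state and continue up to $j=m$.

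\smallskip
\emph{Step 2: the region $2-s<r<4+s$.}
Off the teeth, this region lies over rectangles between consecutive teeth. Over each rectangle, the regular points form a connected dense set. For the rectangle that contains the chamber, this is Lemma~\ref{lem:connected}. Lemma~\ref{lem:slide} moves a regular point into a notch of $V^0$, and Lemma~\ref{lem:notch} moves it into $V^0$. By Step~1, the whole region is $s$-good.

\smallskip
\emph{Step 3: orbits between $V^0_s$ and $V^j_s$ inside one arm.}
Such orbits lie over one of three rectangles. One is between the long tooth and $Q^j_s$, and the other two are directly above and below the short tooth. Each rectangle has left side $r=4+s$. Move a point through its rectangle until $r<4+s'$, and apply $(*)$ and Step~2.

\smallskip
\emph{Step 4: orbits that leave the arms.}
Work in $F\times\R$. By an \emph{$s$-gap} over $y\in F$ we mean a component of what remains of $\{y\}\times\R$ after removing the parts $r\leq10-s$ of all arms. A gap is \emph{outer} if it joins two consecutive arms, and \emph{inner} if it joins two sheets of the same arm. A \emph{gap point} is a point of the closure of a gap that is not interior to an arm. By the mirror symmetry, the gap points of one gap lie on a single $Z$-orbit. Every regular orbit that does not stay inside an arm passes through a gap point. Those with $r<4+s$ are covered by Step~2.

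First consider an outer gap over $y$, between arms $j$ and $j+1$. Call \emph{critical} the circle $r=4+s$ and the projections of the curves $r=10-s$ of these two flanges. By density, we may assume that $y$ is not critical, and that its $\xi_j$-orbit $y(u)$, $0\leq u\leq u_0$, ends on the circle $r=3$. By compatibility, this orbit crosses the critical curves transversally. Let $n$ be the number of crossings, counted with multiplicity. We prove by induction on $n$ that the gap points are $s$-good.

Join the given gap point along its orbit to the lower endpoint of the gap. Then move that endpoint along its sheet, above $y(u)$. Up to the first crossing this gives a path $x(u)$ of regular points. If $n=0$, the path ends in the region of Step~2, and $(*)$ applies.

Otherwise, let $u_1$ be the first crossing time, and take $s'>s$ close to $s$. For the parameter $s'$ there are still $n$ crossings. Each occurs slightly \emph{earlier} than before, because $\xi_j$ points out of both flanges and into the disk $r\leq4+s$. Choose $u'<u_1$ later than those that came from $u_1$. Then $x(u')$ is a gap point of an outer $s'$-gap with fewer than $n$ crossings ahead. It is $s'$-good by induction, and $(*)$ applies.

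For an inner gap of arm $j$, use the same induction with only the curve $r=10-s$ of that flange. The case $n=0$ cannot occur, since there is a single sheet over $\{r\leq9\}$. In the inductive step, the $s'$-gap containing $x(u')$ is either inner with fewer crossings, or outer. In the latter case $x(u')$ is a limit of the gap points already treated. So it is $s'$-good in both cases.

Thus all gap points are good, by closedness. A regular gap point remains a gap point for nearby parameters, so $(*)$ extends goodness along its $Z$-orbit.

\smallskip
\emph{Step 5: the remaining points.}
A symmetry moves a point of $\intr V^j_s$ close to the side that faces the long tooth. Erosion then puts it in a region of Step~3. A point over the mouth \eqref{eq:mouth} is moved into $\intr V^j$ by Lemmas~\ref{lem:slide} and~\ref{lem:notch}. We have now covered $\intr V_s$ and all regular points, which together are dense.
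\end{proof}

\subsection{Moving the Cantor set}

\begin{proposition}\label{prop:cantor}
Suppose that an open set $U$ meets the interior of every core of a state $\g$. Then $\g$ is a limit of states that have the same property and whose Cantor set meets $U$.
\end{proposition}

\begin{proof}
We may assume that $\g$ is standard and normal. The set $U$ contains a product $B_0\times J$, where $B_0\subset\intr Q^0_s$ is a disk and $J$ is an arc shorter than $1/q$. We make finitely many perturbations, each arbitrarily small, and keep the name $g$. All erosions will be so slight that $U$ continues to meet every core.

Fix a field $\partial_L$ with $\dd L(\partial_L)=1$. \emph{Pushing by $v$} means composing $g$ with the map that moves each point $x$ along $\partial_L$ for time $v(x)$.

\smallskip
\emph{Step 1: switching off the drift.}
Put $\Sigma=\{L=0\}$. Push by $-\kappa_n(L-L\circ g^{-1})$, with $\kappa_n$ as in \eqref{eq:flat}. Then push by a small nonnegative function that is a positive multiple of $e^{-1/L^2}$ on a fixed neighborhood of $K$. We still have $L\circ g\geq L$ on a fixed neighborhood $\Omega$ of $K$. Very near $K$, the surface $\Sigma$ is now invariant, and $L\circ g-L$ is flat along it.

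The set $\Lambda=\Lambda(g)$ contains $K$ and is close to it. By Lemma~\ref{lem:lyap}, it lies in $\Sigma$. The projection of $g$ to $\Sigma$ along $\partial_L$ has not changed. It has $K$ as a hyperbolic set, so it is expansive near $K$. Small neighborhoods of $K$ have small components, so $\Lambda$ is totally disconnected.

\smallskip
\emph{Step 2: two arcs.}
Fix $x_0=\chi(y_0)\in K$. Choose points $x^+,x^-\notin\Lambda$ on its local unstable and stable curves in $\Sigma$, respectively. The forward orbit of $x^+$ tends to the top of the chamber, and the backward orbit of $x^-$ tends to the bottom. Take ends there, with time coordinates $\tau^\pm$, whose range $[r_1,r_2]$ contains the radii of $C$ in its interior. Choose $n_\pm\in q\Z$ so that the points $p^\pm=g^{\pm n_\pm}(x^\pm)$ lie in these ends. Put $L^\pm=L\circ g^{\mp n_\pm}$ near $p^\pm$.

Points near $p^+$ with $L^+<0$ are regular. Indeed, suppose that the backward orbit of such a point eventually stayed in $C\times\T$. By continuity and \eqref{eq:iso}, it would stay in $\Omega$ from time $-n_+$ on. Then $L$ would not increase along it and would tend to $0$, which is impossible. In the same way, points near $p^-$ with $L^->0$ are regular.

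Following orbits into the two ends identifies the regular points with $r_1\leq r\leq r_2$ with open subsets of two copies of $\mathcal A\times\R$. Fix distinct $\theta^\pm\in\intr J$. By Lemma~\ref{lem:connected}, there are arcs $\Gamma^\pm$ in these copies with the following properties.
\begin{itemize}
\item $\Gamma^\pm$ starts at $r=r_1$ along the line $\{\theta=\theta^\pm,\ \tau^\pm=0\}$.
\item It ends at $p^\pm$, transversally to $\{L^\pm=0\}$, coming from the side $\pm L^\pm<0$.
\item All its other points are regular.
\end{itemize}
The orbit spaces are three-dimensional. By general position, we may therefore assume that each arc embeds in its orbit space, and that no orbit meets both arcs.

An arc with a free endpoint can be shrunk along itself by an ambient isotopy. So there are $S^\pm\in\mathcal D$ that carry the segments
\[
 I^\pm=\{r_1\leq r\leq r_*,\ \theta=\theta^\pm,\ \tau^\pm=0\}
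\]
onto $\Gamma^\pm$, with any compatible orientation-preserving germ at the free endpoint. Cut off their generating fields to obtain a map $W$ that equals $S^\pm$ deep in the two ends and is the identity on $C\times\T$. Apply Lemma~\ref{lem:smooth}. In its proof we keep the speed independent of $r\in[r_1,r_2]$ throughout the eroded layers, so the coordinates $\tau^\pm$ extend.

After this change of coordinates, we enlarge $C$ and adjust $n_\pm$ and $\tau^\pm$ by multiples of $q$. We then have $\Gamma^\pm=I^\pm$. By the choice of germs, we may also assume that
\begin{equation}\label{eq:germ}
 L^+=r-r_*\ \text{ near }p^+,\qquad L^-=r_*-r\ \text{ near }p^-,
\end{equation}
that the unstable curve at $p^+$ is tangent to $\partial_\theta$, and that the stable curve at $p^-$ is tangent to $\partial_\tau$.

Let $N^\pm$ be small neighborhoods of $p^\pm$. The compact set $I^-\setminus N^-$ consists of regular points whose orbits miss $I^+$, and the symmetric statement holds for $I^+\setminus N^+$. So sufficiently thin neighborhoods $\mathcal T^\pm$ of $I^\pm$ have the following property.
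\begin{enumerate}
\item[$(**)$] An orbit through $\mathcal T^-$ that later meets $\mathcal T^+$, or converges to $\Lambda$, passes through $N^-$. The same holds with time and signs reversed.
\end{enumerate}
By \eqref{eq:iso}, the orbit segments in $(**)$ stay close to the union of $\Lambda$ and the orbits of $p^\pm$, as close as we wish when $N^\pm$ are small.

\smallskip
\emph{Step 3: closing a loop.}
Erode once more, with speed $c$ on a thin layer of $Q^0_s$ along the top, the left side, and the bottom of the chamber. As before, keep the speed independent of $r$ in the two ends.

In the $(r,\theta)$-plane, draw a U-shaped arc with $\theta\in J$. It runs from $(r_*,\theta^+)$ along $\theta=\theta^+$ into the left layer, turns there, and returns along $\theta=\theta^-$ to $(r_*,\theta^-)$. Let $B$ be a thin rectangle around it. Choose its coordinates so that, for some $l>0$,
\[
 y_1=\pm(l+r-r_*),\qquad y_2=\pm(\theta-\theta^\pm)
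\]
on the two legs. Lift $B$ to a graph $z=z_c(r,\theta)$ inside the slow layer. The first leg lies horizontally in the top layer, the second lies horizontally in the bottom layer, and the height changes only in the left layer.

Place the legs at levels $\tau^\pm=\pm k_\pm$ with $k_\pm\in q\Z$, and put
\[
 k=n_++k_++k_-+n_-.
\]
The returns of $x_0$ to any neighborhood under $g^q$ have bounded gaps. Shifting the first leg by $O(c)$, we can therefore make $g^k(x_0)$ as close to $x_0$ as we wish. We can do this so that $z_c$ converges as $c\to0$. Applying a symmetry that expands $B_0$ before eroding, we may also assume that $U$ contains a fixed neighborhood of the graph.

Near the graph use the time coordinate $\tau=(z-z_c)/c$. Let $S$ be the shear generated by $-2l\,\gamma(y_2,\tau)D$. Here $0\leq\gamma\leq1$, the function $\gamma$ equals $1$ near $(0,0)$, and it has very small support modulo $q$. The field $D$ satisfies $0\leq D\leq\partial_1$, with $D=\partial_1$ near $[-l,l]$. We take the support so thin that, for $r\geq r_1$, it lies in the orbits of $\mathcal T^\pm$.

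By Lemma~\ref{lem:plug}, a perturbation near the graph and its rotates, tending to zero with $c$, applies $S$ to the orbits that cross the graph. Call the resulting loaded model $\tilde g$. The shear decreases $y_1$ by at most $2l$. So \eqref{eq:germ} gives
\begin{equation}\label{eq:mono}
 L^-\circ S\geq L^+\quad\text{on }N^+\cap S^{-1}(N^-),
\end{equation}
with equality near $p^+$. Moreover, $S(p^+)=p^-$.

Consider an orbit in $\Lambda(\tilde g)$. If $S$ never moves it, it lies in $\Lambda$. Suppose that $S$ moves it at some crossing. Away from $C\times\T$ and the plugin, orbits rise and preserve $r$ and $\theta$ modulo $1/q$, so they cross the graph only once. Hence, after this crossing, the orbit must be on the lower leg and below $C$. It then converges to $\Lambda$, or it is moved again on the upper leg. By $(**)$, it passes through $N^-$. By the same argument in negative time, it came through $N^+$.

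Define $\tilde L$ near $\Lambda(\tilde g)$ as follows. It equals $L$ very near $\Lambda$, the backward orbit of $x^+$, and the forward orbit of $x^-$. On the segments from near $x^+$ through $N^+$ and the plugin, up to the step before $N^-$, it is constant and equal to the value of $L^+$ in $N^+$. On the segments from $N^-$ to near $x^-$, it is constant and equal to the value of $L^-$ in $N^-$. These regions are disjoint, apart from the matching ends, when $N^\pm$ are small. So $\tilde L$ is smooth and has no critical points. By \eqref{eq:mono},
\[
 \tilde L\circ\tilde g\geq\tilde L\quad\text{near }\Lambda(\tilde g).
\]

\smallskip
\emph{Step 4: rerouting the subshift.}
Near $x^+$, the map $\tilde g^k$ is independent of $c$ and preserves $L$. It sends the unstable curve of $x_0$ across the stable curve of $x_0$, transversally in $\Sigma$. Since $g^k(x_0)$ is close to $x_0$, the image also crosses the stable curve of $g^k(x_0)$ transversally. We obtain a point $x_1\notin K$ with
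\[
 d(\tilde g^nx_1,\tilde g^nx_0)\longrightarrow0\qquad(n\to\pm\infty).
\]
Its orbit $O$ crosses the plugin, and therefore meets $U$. Near $K\cup O$, the surface $\tilde\Sigma=\{\tilde L=0\}$ is invariant, and $\tilde L\circ\tilde g-\tilde L$ is flat along it. By transversality, $K\cup O$ is a hyperbolic set in $\tilde\Sigma$.

Take $n$ large, and then a very small clopen neighborhood $Y_1$ of $y_0$. Define $\chi_1=\tilde g^jx_1$ on $\sigma^jY_1$ for $|j|\leq n$, and $\chi_1=\chi$ elsewhere. Then $\chi_1$ is continuous, and $\tilde g\circ\chi_1$ is uniformly close to $\chi_1\circ\sigma$. The shadowing theorem \cite[Theorem~18.1.3]{KH} gives a continuous map $\chi':Y\to\tilde\Sigma$, close to $\chi_1$, with $\tilde g\circ\chi'=\chi'\circ\sigma$. In particular, $K'=\chi'(Y)$ meets $U$.

The map $\chi'$ is injective. Indeed, $x_1$ is isolated in $K\cup O$, so two points with the same image visit $Y_1$ at the same times. Their orbits are then close at all times, and so they coincide. Also,
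\[
 \sup_\mu\mu\{\chi_1\neq\chi\}\leq(2n+1)\sup_\mu\mu(Y_1).
\]
The right side tends to zero as $Y_1$ shrinks, because $Y$ has no periodic points. Hence $\sup_\mu\int d(\chi',\chi)\dd\mu$ is arbitrarily small.

\smallskip
\emph{Step 5: switching on the drift.}
Push $\tilde g$, in the direction of increasing $\tilde L$, by a small function $\rho\geq0$. Choose $\rho$ flat on $K'$ and positive on the rest of a neighborhood of $\Lambda(\tilde g)$. By \eqref{eq:iso} and Lemma~\ref{lem:lyap}, the resulting map $g'$ has $\Lambda(g')=K'$. The function $\tilde L$ satisfies (L1) and (L2), so $g'$ and $\chi'$ define a standard state. Undoing the changes of coordinates gives the required state near $\g$. Its cores are contained in those of $\g$.
\end{proof}

\begin{proposition}\label{prop:step}
Let $U\subset M$ be open and nonempty, and let $\varepsilon>0$. Every state is a limit of states for which every forward orbit meets $U$, and the invariant measures on each core form a set of diameter less than $\varepsilon$.
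\end{proposition}

\begin{proof}
By Propositions~\ref{prop:cores} and~\ref{prop:cantor}, we may assume that $U$ meets $K$ and the interior of every core. In standard coordinates, $U$ contains products $B_i\times J_i\subset V^i_s$ of a disk and an arc. Fix $s'>s$. Choose a symmetry $H$ that contracts each disk $Q^i_{s'}$ into a very small disk in $B_i$.

Let $\g_n\to\g$ have parameter $s'$ and irrational rotation. Then $H\g_n\to\g$. In the $i$th core of $H\g_n$, the invariant measures are all close to one measure on a circle, and every orbit meets $U$. Every orbit in $K$ meets $U$ by minimality. Every $\omega$-limit set contains an orbit of one of these two kinds.
\end{proof}

\section{Passing to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:subshift}]
Let $(U_k)_{k\geq1}$ be a basis of nonempty open sets of $M$. Start from a state $\g_0$ given by Lemma~\ref{lem:start}. Obtain $\g_k=(g_k,\chi_k,V_k)$ from $\g_{k-1}$ by Proposition~\ref{prop:step}, with $U=U_k$ and $\varepsilon=1/k$. Put
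\[
 \Delta_k=\sum_{i\geq k}\Delta(\g_{i+1},\g_i).
\]
We may prescribe a bound for $\Delta_k$ after $\g_k$ has been chosen.

The derivatives $Dg_k^n$ are bounded on $V_k$, uniformly in $n$. So we can choose $n_k$ with $\log^+\|Dg_k^{n_k}\|<n_k/k$ on $V_k$. Let $d_k\in(0,1]$ be a lower bound for the distances between the $\chi_k$-images of distinct cylinders on the coordinates $[-k,k]$. We require $\Delta_k\leq2^{-k}d_k$. We also require that every $h$ with $d_\infty(h,g_k)\leq\Delta_k$ satisfy the following.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every forward orbit of $h$ meets $U_k$.
\item Every $\nu\in\Minv(h)$ is within $1/k$ of $\Minv(g_k)$.
\item If $d_*(\nu,\Minv(g_k|_{V_k}))\leq\Delta_k$, then $\int\log^+\|Dh^{n_k}\|\dd\nu<2n_k/k$.
\end{enumerate}
All three hold for small $\Delta_k$, by compactness. The maps $g_k$ converge to some $h\in\Diff_0^\infty(M)$, which is minimal by (a).

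For every $\mu\in\Minv(\sigma|_Y)$, the maps $\chi_k$ converge $\mu$-almost everywhere to a limit $\chi$, and
\[
 \int d(\chi,\chi_k)\dd\mu\leq2^{-k}d_k .
\]
By the Borel--Cantelli lemma, almost every point satisfies $d(\chi,\chi_k)<d_k/2$ for all large $k$. Let $Y_0$ be the set of points whose iterates all have these two properties. It is an invariant Borel set of full measure for every $\mu$, and $\chi\circ\sigma=h\circ\chi$ on it. Two points of $Y_0$ with the same image agree on $[-k,k]$ for all large $k$. So $\chi$ is injective, and it is a Borel isomorphism onto a Borel set.

The map $\chi_*$ is therefore an affine bijection onto the face
\[
 \mathcal F=\{\nu\in\Minv(h):\nu(\chi(Y_0))=1\}.
\]
It is the uniform limit of the continuous maps $(\chi_k)_*$. Hence it is a homeomorphism, and $\mathcal F$ is closed.

Choose a $g_k$-invariant measure $\nu_{k,i}$ on the $i$th core of $\g_k$. Pass to a subsequence along which $\nu_{k,i}\to\nu_i\in\Minv(h)$ for $0\leq i\leq m$. Every $g_k$-invariant measure is carried by $\chi_k(Y)\cup V_k$. So it is within $1/k$ of the convex hull of $(\chi_k)_*\Minv(\sigma|_Y)$ and the measures $\nu_{k,i}$. By (b), $\Minv(h)$ is the convex hull of $\mathcal F$ and $\nu_0,\dots,\nu_m$.

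Finally, the triangle inequality gives $d_*(\nu_i,\Minv(g_k|_{V_k}))\leq\Delta_k$ for every $k$. By (c) and subadditivity, $\nu_i$ has no positive Lyapunov exponent. Ruelle's inequality \cite{Ruelle} gives $h_{\nu_i}(h)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The integer $m$ comes from Lemma~\ref{lem:flange}, and does not depend on $Y$. Apply Theorem~\ref{thm:subshift} to the subshift of Lemma~\ref{lem:inputs}(i). This gives (i) and (ii). Almost every ergodic component of $\nu_0$ has zero entropy, so $0\in\He(h)$. Now (iii) follows from (i), (ii), and the variational principle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (i), let $\mathscr S$ be the simplex of probability measures on $A$, and let $\mathfrak e$ be the barycenter, as in \cite{LT}. For (ii), Krieger's theorem \cite{Krieger} gives a minimal uniquely ergodic subshift isomorphic to the given system. Apply Theorem~\ref{thm:subshift} to it.
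\end{proof}

\section{Minimal counterexamples near the identity}\label{sec:near}

\begin{proof}[Proof of Theorem~\ref{thm:near}]
There are compactly supported disk diffeomorphisms $G$, arbitrarily close to the identity, with a transverse homoclinic point. For instance, split a homoclinic loop of the time-$\varepsilon$ map of a flow. Such a $G$ has a hyperbolic set that is a finite cyclic tower over the full two-shift. Inside it, take the tower $Y$ over a minimal uniquely ergodic subshift of positive entropy. Then $Y$ is itself conjugate to a minimal uniquely ergodic subshift of positive entropy.

Carry out Lemma~\ref{lem:start} with this $G$, with the linear isotopy from the identity to $G$, and with $a$ and $\varepsilon$ small. The map $g_0$ is then arbitrarily close to $\id_M$. Taking $\Delta_0$ small in Section~\ref{sec:limit} gives a minimal $h$ arbitrarily close to $\id_M$. It has at most $m+2$ ergodic measures, and $\He(h)=\{0,\htop(\sigma|_Y)\}$.

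This yields the sequence $h_j$. Its positive entropy values satisfy
\[
 c_j\leq3\log^+\sup_M\|Dh_j\|\longrightarrow0.\qedhere
\]
\end{proof}

\end{document}
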